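\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Path}{\operatorname{Path}}

\newtheoremstyle{upright}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{upright}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\ $\blacksquare$\par\medskip}
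\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Connectedness theorems\\[1mm] for hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\small
\hspace{0.15\linewidth}
\begin{minipage}[t]{0.75\linewidth}
Let $X$ be a hyperk\"ahler manifold of complex dimension $2n$, deformation
equivalent to a Hilbert scheme of points on a K3 surface. We prove that the
Fulton--Hansen connectedness theorem and the Barth--Larsen theorem hold on
$X$, with the same bounds on the codimension as on $\C P^n$. In particular,
$\pi_i(X,Z)=0$ for $i\leq n-2k+1$ whenever $Z$ is a connected submanifold of
codimension $k$. For $X$ projective, two irreducible subvarieties whose
codimensions add up to less than $n$ have connected intersection. No
positivity is required of the subvarieties. The proof works for every simple
hyperk\"ahler manifold without trianalytic subvarieties. It uses Morse theory
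on the space of paths, and a rigidity theorem which turns a degeneracy of the
second variation into a compact trianalytic subvariety.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{An overview}

\subsubsection{Manifolds without trianalytic subvarieties}

A compact hyperk\"ahler manifold $(M,g,I,J,K)$ of complex dimension $2n$ is
{\bf simple} if it is simply connected and its holonomy group is $Sp(n)$. A
closed subset of $M$ is {\bf trianalytic} if it is complex analytic for each
complex structure $aI+bJ+cK$, $a^2+b^2+c^2=1$. We study the complex manifolds
$X$ which satisfy the following condition.
\begin{equation}\tag{$*$}
\begin{minipage}{0.82\linewidth}
There is a simple hyperk\"ahler manifold $M$ with $X=(M,I)$, such that the only
irreducible trianalytic subvarieties of $M$ are the points and $M$ itself.
\end{minipage}
\end{equation}

By a theorem of Verbitsky, $(*)$ holds for every manifold of
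{\bf $K3^{[n]}$-type}, that is, for every K\"ahler deformation of the Hilbert
scheme of $n$ points on a K3 surface (Proposition \ref{K3n}). This includes all
the projective ones.

In \cite{V4}, Verbitsky used the absence of trianalytic subvarieties to control
the singularities of hyperholomorphic sheaves, in a search for new
hyperk\"ahler manifolds. According to the classification announced in \cite{EM}
(see also \cite{FWZ}), there are no new ones with $b_2\geq 5$. We do not use
this classification. We show that $(*)$ has strong consequences for the
geometry of $X$ itself: it governs the topology of \emph{all} subvarieties of
small codimension.

\subsubsection{Statement of the results}

Let $X$ satisfy $(*)$, with $\dim_\C X=2n$. Denote by
$\Delta\subset X\times X$ the diagonal. For us, a connected space is non-empty.

\begin{theorem}\label{FH}
(Connectedness) Assume that $X$ is projective. Let $Y$ be an irreducible
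projective variety, and $f:Y\to X\times X$ a morphism with $\codim f(Y)<n$.
Then $f^{-1}(\Delta)$ is connected. If $Y$ is normal and $f$ is finite, then
$\pi_1(f^{-1}(\Delta))\to\pi_1(Y)$ is surjective.
\end{theorem}

\begin{corollary}\label{FHcor}
Assume that $X$ is projective.
\begin{description}
\item[(i)] If $Z_1,Z_2\subset X$ are irreducible subvarieties with
$\codim Z_1+\codim Z_2<n$, then $Z_1\cap Z_2$ is connected.
\item[(ii)] Let $Z$ be an irreducible projective variety of dimension $2n-k$,
with $2k<n$. Then every unramified morphism $Z\to X$ is a closed embedding.
\item[(iii)] Every normal irreducible subvariety of $X$ of codimension $k$, with
$2k<n$, is simply connected.
\end{description}
\end{corollary}

\begin{theorem}\label{BL}
(Barth--Larsen theorem) Let $Z\subset X$ be a compact connected complex
submanifold of codimension $k$. Then
\[ \pi_i(X,Z)=0\quad\text{for } i\leq n-2k+1. \]
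In particular, $H^i(X,\Z)\to H^i(Z,\Z)$ is an isomorphism for $i\leq n-2k$, and
$Pic(X)\cong Pic(Z)$ for $2k\leq n-2$.
\end{theorem}

Both theorems follow from one statement on path spaces (Theorem \ref{main}).
Neither bound can be improved by one (Remark \ref{sharp}). The theorems do not
cover the generalized Kummer manifolds and O'Grady's sixfolds, which always
contain trianalytic subvarieties.

\subsubsection{Earlier work}

For $\C P^n$ in place of $X$, with the same bounds on the codimension, these
statements are due to Fulton and Hansen \cite{FH}, Deligne (see \cite{FL}),
Barth \cite{Ba} and Larsen \cite{La}. The classical extensions rely on
positivity. Either the ambient manifold is homogeneous or positively curved
(\cite{FL}, \cite{De}, \cite{SW}, \cite{FMR}), or the subvariety is cut out by
a section of an ample bundle.

A simple hyperk\"ahler manifold has no holomorphic vector fields, and its
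tangent bundle is not nef. Its subvarieties can be exceptional loci of
birational contractions, and our theorems apply to these too.

For divisors, a substitute for positivity was found by Verbitsky \cite{V6}. He
proved vanishing theorems for line bundles by taking the trace of the curvature
along quaternionic lines. Our starting point is the same trace, applied to the
distance function. The use of the second variation of energy goes back to
Frankel \cite{Fra}. Its extension to Morse theory on path spaces is due to
Schoen and Wolfson \cite{SW} and to Fang, Mendon\c{c}a and Rong \cite{FMR}.

\subsection{The idea of the proof}

Let $\gamma$ be a geodesic and $e$ a parallel vector field along it. On
$\C P^n$, the second variations of energy in the directions $e$ and $Ie$ have
negative sum. This bounds the Morse index of $\gamma$ from below, and the
connectedness theorems follow.

On a hyperk\"ahler manifold, the second variations in the four directions
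$e,Ie,Je,Ke$ have sum \emph{zero}. If this sum were negative, we would get the
same index bound as on $\C P^n$. The difference is essential: the sum is also
zero on tori and on products of K3 surfaces, where the theorems are false.

We show that under $(*)$ the sum becomes negative after a small perturbation of
the energy. By the Hahn--Banach theorem, the obstruction to such a perturbation
is a measure, harmonic along the degenerate quaternionic lines. Given this
measure, we continue the geodesics to complex values of time, using $I$ and $J$
in turn. The process stops at a germ of a proper quaternionic submanifold. We
then prove that a manifold which contains such a germ contains a compact
trianalytic subvariety, contrary to $(*)$.

\subsection{Contents}

\begin{itemize}
\item Section \ref{prelim} collects the facts on hyperk\"ahler manifolds that we
need, and computes the quaternionic Hessian of the distance.
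\item In Section \ref{measures} we construct quaternionic submanifolds from
harmonic measures.
\item In Section \ref{closure} we pass from local quaternionic submanifolds to
compact ones.
\item In Section \ref{concavity} we perturb the energy.
\item Section \ref{morse} contains the Morse theory and the proofs of the results
stated above.
\end{itemize}

\section{Hyperk\"ahler manifolds}\label{prelim}

From now on, $M$ is a simple hyperk\"ahler manifold of complex dimension $2n$.
Its metric is real analytic. Therefore every open subset of $M$ has local
holonomy $Sp(n)$, and admits no proper non-zero parallel subbundle of $TM$. We
write $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$. The symbol $\sum_q$ denotes
the sum over $q\in\{1,I,J,K\}$.

\subsection{Trianalytic subvarieties}

The following consequence of Verbitsky's results is known; compare \cite{SV}.

\begin{proposition}\label{K3n}
Every manifold $X$ of $K3^{[n]}$-type satisfies $(*)$.
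\end{proposition}

\begin{pf}
We use three results.
\begin{description}
\item[(a)] A closed complex subvariety of $(M,I)$ is trianalytic if and only if
its class is $SU(2)$-invariant (\cite{V1}).
\item[(b)] The algebras $\mathfrak{su}(2)$ of all hyperk\"ahler structures in a
deformation class generate an action of
$\mathfrak g=\mathfrak{so}(H^2(M,\R))$ on $H^*(M,\R)$. Here $\mathfrak{su}(2)$
is the algebra of rotations of $\langle\omega_I,\omega_J,\omega_K\rangle$. Any
two complex structures in the class are joined by a chain of twistor curves
(\cite{V2}).
\item[(c)] Let $S$ be a Mumford--Tate generic K3 surface without automorphisms.
Then $S^{[n]}$, with any compatible hyperk\"ahler structure, has no proper
trianalytic subvarieties of positive dimension (\cite{V3}).
\end{description}
As the K\"ahler class $\omega$ of $X$ varies, the corresponding algebras
$\mathfrak{su}(2)_\omega$ generate $\mathfrak g$. If an integral class is not
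$\mathfrak g$-invariant, the $\omega$ for which it is
$\mathfrak{su}(2)_\omega$-invariant lie in a proper linear subspace of
$H^{1,1}(X,\R)$. Choose $\omega$ outside these countably many subspaces. Then
every trianalytic subvariety has a $\mathfrak g$-invariant class. By (a), it
remains trianalytic along any chain of twistor curves. By (b) and (c), it is
finite or equal to $X$.
\end{pf}

\subsection{Quaternionic linear algebra}

\begin{lemma}\label{linalg}
\begin{description}
\item[(i)] Let $S:E\times E\to E'$ be a symmetric real bilinear map of
quaternionic vector spaces which is $\HH$-linear in the second argument. Then
$S=0$.
\item[(ii)] For $e,v\in T_xM$, we have $\sum_q R(qe,v)qe=0$. The same holds for
any covariant derivative $\nabla_zR$ in place of $R$.
\item[(iii)] Let $L$ be a Hermitian form on $(\HH^n,I)$ such that $L(e)+L(Je)<0$
for all $e\neq0$. Then $L$ is negative definite on a complex subspace of
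dimension $n$.
\end{description}
\end{lemma}

\begin{pf}
(i) The vector $S(Ia,Jb)$ is equal to both $IJS(a,b)$ and $JIS(a,b)$.

(ii) The form $\sum_q\langle R(qe,v)z,qe\rangle$ is symmetric in $v,z$, so we
may take $z=v$. The Bianchi identity gives
\[ \langle R(e,v)v,e\rangle+\langle R(Ie,v)v,Ie\rangle
   =\langle R(v,Iv)Ie,e\rangle . \]
Since $R(v,Iv)$ commutes with $J$, the right side changes sign when $e$ is
replaced by $Je$. The tensor $\nabla_zR$ has the same symmetries as $R$.

(iii) Otherwise $L\geq0$ on a complex subspace $V$ of dimension $n+1$. A
non-zero vector of $V\cap JV$ gives a contradiction.
\end{pf}

\begin{definition}
A {\bf quaternionic submanifold} of $M$ is a connected real analytic
submanifold $Y$, not necessarily closed, whose tangent spaces are
$\HH$-invariant. It is {\bf non-trivial} if $0<\dim Y<\dim M$.
\end{definition}

The second fundamental form of such a $Y$ vanishes, by Lemma \ref{linalg} (i).
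So $Y$ is totally geodesic and hyperk\"ahler, and hence Ricci-flat.

\subsection{The quaternionic Hessian of the distance}

For a function $\varphi$ on a hyperk\"ahler manifold, put
\[ \cL\varphi(a)=\nabla^2\varphi(a,a)+\nabla^2\varphi(Ia,Ia),\qquad
   \cH\varphi(a)=\cL\varphi(a)+\cL\varphi(Ja). \]
Thus $\cL\varphi$ is the Levi form for $I$, and $\cH\varphi$ is the quaternionic
Hessian of \cite{AV}. The powers of $M$ carry the product hyperk\"ahler
structure.

Let $U\subset M\times M$ be the set of pairs whose distance is less than the
injectivity radius. The function $\rho(x,y)=\frac12 d(x,y)^2$ is real analytic
on $U$. For $(x,y)\in U$, let $\gamma:[0,1]\to M$ be the shortest geodesic from
$x$ to $y$. For a vector field $e$ along $\gamma$, put
$\bar e=(e(0),e(1))\in T_{(x,y)}U$.

\begin{lemma}\label{distance}
Let $e$ be parallel along $\gamma$. Then $d\rho(\bar e)=0$ and
$\cH\rho(\bar e)\leq0$. If $\cH\rho(\bar e)=0$, then for all $q\in\HH$ the
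field $qe$ is a Jacobi field, and $\nabla^2\rho(q\bar e,\cdot)=0$.
\end{lemma}

\begin{pf}
The first claim is the first variation formula. Put $v=\dot\gamma$ and consider
the index form
\[ \mathbf I(a,b)=\int_0^1\big(\langle\nabla_va,\nabla_vb\rangle
   -\langle R(a,v)v,b\rangle\big)\,dt . \]
We have $\nabla^2\rho(\bar a,\bar b)=\mathbf I(a,b)$ whenever $b$ is a Jacobi
field. By the index lemma, $\nabla^2\rho(\bar a,\bar a)\leq\mathbf I(a,a)$, with
equality only if $a$ is a Jacobi field. Lemma \ref{linalg} (ii) gives
$\sum_q\mathbf I(qe,qe)=0$. Hence $\cH\rho(\bar e)\leq0$, and equality forces
$e,Ie,Je,Ke$ to be Jacobi fields. A parallel Jacobi field $a$ satisfies
$R(a,v)v=0$, so $\mathbf I(a,\cdot)=0$.
\end{pf}

\begin{definition}
A vector $\bar e\neq 0$, with $e$ parallel, is {\bf degenerate} if
$\cH\rho(\bar e)=0$.
\end{definition}

\section{Harmonic measures and quaternionic submanifolds}\label{measures}

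Verbitsky showed that the complex deformations of a compact trianalytic
subvariety are trianalytic and mutually isometric (\cite{V5}). In this section
we prove an analogue in which the subvariety is replaced by a measure.

\subsection{Admissible families}

\begin{definition}
Let $\Omega$ be a real analytic manifold. A {\bf probe} is a 2-jet at $0$ of a
map $u:\HH\to\Omega$. A {\bf harmonic measure} is a compactly supported
probability measure $\mu$ on the space of probes such that
\begin{equation}\label{harm}
\int\Delta_\HH(\varphi\circ u)(0)\,d\mu(u)=0
\quad\text{for all }\varphi\in C^\infty(\Omega).
\end{equation}
Here $\Delta_\HH$ is the Laplacian of $\HH=\R^4$. We denote by
$C_\mu\subset\Omega$ the compact set $\{u(0)\mid u\in\supp\mu\}$.
\end{definition}

\begin{definition}
Let $S\subset\R^k$ be open and connected. Let $(s,p)\mapsto F_s(p)$ be a real
analytic map to $M$, defined near $S\times C_\mu$ in $S\times\Omega$. We call
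$F$ an {\bf admissible family} if for all $s\in S$ and $u\in\supp\mu$, the jet
$w=F_s\circ u$ satisfies the following conditions at $0$.
\begin{description}
\item[(i)] Its differential is $\HH$-linear: $dw(q)=q\,dw(1)$.
\item[(ii)] Its tension $\sum_q\nabla dw(q,q)$ vanishes.
\end{description}
\end{definition}

Write $F$ in $I$-holomorphic coordinates on $M$, and let $s$ take complex values
in its Taylor series. This does not depend on the coordinates. Since $C_\mu$ is
compact, we obtain a real analytic family $F^I$ over a connected neighbourhood
$S'$ of $S$ in $\C^k$, which is $I$-holomorphic in $s$. The family $F^J$ is
defined in the same way.

\begin{proposition}\label{complexify}
Let $F$ be an admissible family. Then $F^I$ and $F^J$ are admissible, for $S'$
small enough. Moreover, for $u\in\supp\mu$ and $q\in\HH$, the vector field
$d(F_s\circ u)(q)$ is parallel along the map $s\mapsto F_s(u(0))$.
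\end{proposition}

\begin{pf}
By symmetry, it suffices to consider $F^I$. Put $w_s=F^I_s\circ u$. All
derivatives along $\HH$ are taken at $0$.

{\bf Step 1:} {\it The differential $dw_s$ is $I$-linear and the tension of
$w_s$ vanishes.} The Hessian of a holomorphic function on a K\"ahler manifold is
complex bilinear. Therefore these two conditions together are equivalent to
\[ d(z\circ w_s)(Iq)=\sqrt{-1}\,d(z\circ w_s)(q),\qquad
   \Delta_\HH(z\circ w_s)=0, \]
where $z$ runs over local holomorphic coordinates on $(M,I)$. These equations
are holomorphic in $s$. They hold for real $s$, and hence for complex $s$.

{\bf Step 2:} {\it The function $\int\varepsilon_s\,d\mu$, where
$\varepsilon_s=|dw_s(1)|^2+|dw_s(J)|^2$, is pluriharmonic.} Restrict $s$ to a
complex line with coordinate $t+\sqrt{-1}\,t'$ and Laplacian $\Delta_s$. Let
$\psi$ be a local K\"ahler potential on $(M,I)$, normalized by
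$\cL\psi(a)=|a|^2$. By Step 1, $\Delta_\HH(\psi\circ w_s)=\varepsilon_s$. Since
$F^I$ is holomorphic in $s$, we also have
$\Delta_s(\psi\circ F^I)=|\partial_tF^I|^2$. The two Laplacians commute, so
\[ \Delta_s\varepsilon_s=\Delta_\HH\big(|\partial_tF^I|^2\circ u\big). \]
The integral of the right side vanishes by \eqref{harm}.

{\bf Step 3:} {\it The differential $dw_s$ is $\HH$-linear.} Let
$\sigma=\omega_J+\sqrt{-1}\,\omega_K$ be the holomorphic symplectic form of
$(M,I)$. Then
\[ |dw_s(J)-J\,dw_s(1)|^2
   =\varepsilon_s-2\operatorname{Re}\sigma\big(dw_s(1),dw_s(J)\big), \]
and $\sigma(dw_s(1),dw_s(J))$ is holomorphic in $s$. By Step 2, the
$\mu$-integral of the left side is pluriharmonic on $S'$. It is non-negative and
vanishes on $S$, so it is zero by the minimum principle. Thus
$dw_s(J)=J\,dw_s(1)$ for all $u\in\supp\mu$. Together with Step 1, this shows
that $F^I$ is admissible.

{\bf Step 4:} {\it The field $a=dw_s(1)$ is parallel.} From
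$\partial_{t'}F^I=I\partial_tF^I$ we obtain
$\nabla_{t'}dw_s(q)=I\nabla_tdw_s(q)$. For $q=1$ and $q=J$ this gives
$JI\nabla_ta=J\nabla_{t'}a=IJ\nabla_ta$. Hence $\nabla_ta=0$.
\end{pf}

\subsection{The quaternionic hull of a family}

\begin{proposition}\label{hull}
Fix $p\in C_\mu$. Any admissible family extends, by adding parameters, to an
admissible family $F$ with the following property. For $s$ in a dense open set,
the image $T_s$ of the differential of $s\mapsto F_s(p)$ is $\HH$-invariant.
\end{proposition}

\begin{pf}
Among all admissible extensions, choose one for which $r=\max_s\dim T_s$ is
largest. By analyticity, $\dim T_s=r$ on a dense open set. At a point of this
set, the corresponding images for $F^I$ and $F^J$ are $T_s+IT_s$ and $T_s+JT_s$.
By Proposition \ref{complexify}, they have dimension at most $r$. So
$IT_s=JT_s=T_s$.
\end{pf}

\section{From quaternionic submanifolds to trianalytic subvarieties}
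\label{closure}

\begin{theorem}\label{closed}
Suppose that $M$ contains a non-trivial quaternionic submanifold. Then $M$
contains an irreducible trianalytic subvariety $Z$ with $0<\dim Z<\dim M$.
\end{theorem}

The proof occupies this section. Real analytic sets of totally geodesic planes
are used in a similar spirit, for hypersurfaces in negative curvature, by Filip,
Fisher and Lowe \cite{FFL}.

\subsection{A minimal set of totally geodesic planes}

Let $4m$ be the largest real dimension of a non-trivial quaternionic
submanifold of $M$. We use the maximality of $m$ in the following form.

\begin{lemma}\label{maximal}
Let $\Psi:T\to M$ be a real analytic map of constant rank, such that the images
of $d\Psi$ are $\HH$-invariant. Assume that $\Psi^*TM$ has a parallel subbundle
of real rank $4m$. Then the rank of $\Psi$ is at most $4m$.
\end{lemma}

\begin{pf}
Locally, the image of $\Psi$ is a quaternionic submanifold. If its dimension
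exceeds $4m$, then $\Psi$ is a submersion. A local section of $\Psi$ then gives
a proper parallel subbundle of $TM$ over an open set, which is impossible.
\end{pf}

Let $\pi:\Gr\to M$ be the bundle of quaternionic $m$-planes in $TM$. Denote by
$E\subset\pi^*TM$ the tautological bundle, and put $N=E^\perp$. The Levi-Civita
connection gives a splitting
\[ T\Gr=\pi^*TM\oplus\Hom_\HH(E,N) \]
into horizontal and vertical parts. By an {\bf analytic subset} of a compact
real analytic manifold we mean the zero set of a family of global real analytic
functions. Such subsets satisfy the descending chain condition (\cite{Fri}).

Let $G\subset\Gr$ be the set of tangent planes to quaternionic submanifolds. We
recall two theorems of Cartan and Hermann, in the form they take for a complete
analytic metric (see \cite{BCO}). A plane $E$ is tangent to a totally geodesic
submanifold if and only if
\[ (\nabla^k_{v,\dots,v}R)(E,E)E\subset E
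   \quad\text{for all }v\in E,\ k\geq0 . \]
In that case it is tangent to a totally geodesic immersion $Y\to M$, with $Y$
complete and simply connected.

So $G$ is a non-empty analytic subset. The tangent planes of each $Y$ define a
horizontal immersion $Y\to G$, which we call a {\bf leaf}. A subset of $G$ is
{\bf saturated} if it is a union of leaves. We fix a minimal non-empty saturated
analytic subset $A\subset G$.

\begin{lemma}\label{smooth}
The set $A$ is a compact real analytic submanifold of $\Gr$.
\end{lemma}

\begin{pf}
Let $\tilde A$ be the preimage of $A$ in the bundle of $Sp(n)$-frames, and
$\mathfrak a$ the ideal of global analytic functions vanishing on $\tilde A$.
This ideal is preserved by $Sp(m)\times Sp(n-m)$. It is also preserved by the
flows of the standard horizontal fields corresponding to $\HH^m\subset\HH^n$.
Hence the function $r(p)=\dim\{d_ph\mid h\in\mathfrak a\}$ on $\tilde A$ is
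invariant under this group and these flows. The locus where $r$ is not maximal
is analytic. It descends to an analytic subset of $\Gr$, as one sees by
averaging a non-negative defining function over the group. This subset is
saturated, so it is empty, and $r$ is constant.

Choose $h_1,\dots,h_r\in\mathfrak a$ with independent differentials at $p$. Near
$p$ they cut out a submanifold $V\supset\tilde A$. The frame bundle is
parallelizable, so Cramer's rule gives global analytic vector fields which
annihilate all $h_i$ and span $TV$ near $p$. Since
$dh\wedge dh_1\wedge\dots\wedge dh_r$ vanishes on $\tilde A$ for all
$h\in\mathfrak a$, these fields preserve $\mathfrak a$. Thus every
$h\in\mathfrak a$ vanishes to infinite order along $V$ at $p$. It follows that
$V=\tilde A$ near $p$.
\end{pf}

The leaves form an analytic foliation of $A$. Its tangent bundle is the
horizontal lift of $E$, and its normal bundle is a subbundle
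\[ \nu\subset N\oplus\Hom_\HH(E,N). \]
Suppose that $\nu=0$. Then a component of $A$ is a compact hyperk\"ahler
manifold of quaternionic dimension $m$, immersed in $M$ holomorphically for all
induced complex structures. Its image is the required subvariety. Therefore
Theorem \ref{closed} is implied by the following proposition.

\begin{proposition}\label{nuzero}
The bundle $\nu$ is zero.
\end{proposition}

We shall often use the following consequence of minimality. Consider the common
kernel of a family of analytic bundle maps on $A$. If its dimension is constant
along the leaves, then it is constant on $A$, and the kernel is an analytic
subbundle. Indeed, the locus where the dimension is largest is analytic and
saturated.

\subsection{Jacobi fields along the leaves}

Along the leaves, $\nu$ has the flat Bott connection. A flat section
$(\xi,\Phi)$ is the first variation of a family of leaves: $\xi$ is the normal
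variation field, and $\Phi$ is the variation of the tangent plane. Since the
leaves are totally geodesic, for $e,e'\in E$ we have
\begin{equation}\label{jacobi}
\nabla_e\xi=\Phi e,\qquad(\nabla_e\Phi)e'=R(e,\xi)e' .
\end{equation}

Let $N_0\subset N|_A$ consist of the vectors which extend to parallel fields
along the leaf. It is the common kernel of the leafwise curvature of $N$ and of
all its leafwise derivatives. So it is an analytic quaternionic subbundle. Let
$N_1$ be its orthogonal complement in $N$.

For $\xi\in N_0$ we have $R(E,E)\xi=0$. By the Bianchi identity, $R(e,\xi)e'$ is
then symmetric in $e,e'$. Lemma \ref{linalg} (i) gives
\begin{equation}\label{Nzero}
R(E,E)N_0=0,\qquad R(E,N_0)E=0 .
\end{equation}
By the pair symmetry of $R$, the space $R(E,N_1)E$ is orthogonal to $N_0$. So
the system \eqref{jacobi} splits according to $N=N_0\oplus N_1$.

\begin{lemma}\label{liouville}
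We have $\nu\subset N_0\oplus\Hom_\HH(E,N_0)$.
\end{lemma}

\begin{pf}
Otherwise \eqref{jacobi} has a non-zero solution $(\xi,\Phi)$ with values in
$N_1$, on some leaf $Y$. By Lemma \ref{linalg} (ii), $\nabla^*\nabla\xi=0$. The
four vectors $\Phi(qe)=q\Phi e$ are orthogonal and have equal length. Hence
\[ \big|\nabla|\xi|^2\big|^2\leq|\xi|^2|\nabla\xi|^2 . \]
For $\delta>0$, put $l=\log(|\xi|^2+\delta)$ and
$g_\delta=|\nabla\xi|^2/(|\xi|^2+\delta)$. Then
\[ |\nabla l|^2\leq g_\delta,\qquad
   \Delta_Yl=2g_\delta-|\nabla l|^2\geq g_\delta . \]
Multiply the last inequality by $\chi^2$, where $\chi$ has compact support, and
integrate by parts. The Cauchy--Schwarz inequality gives
$\int\chi^2g_\delta\leq4\int|\nabla\chi|^2$. Let $\delta\to0$, and put
$g_0=|\nabla\xi|^2/|\xi|^2$. For concentric balls in $Y$ we obtain
\[ \int_{B_r}g_0\leq4r^{-2}\operatorname{Vol}B_{2r}
   \leq Cr^{-2}\operatorname{Vol}B_r . \]
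The second inequality is the Bishop--Gromov theorem, which applies because $Y$
is complete and Ricci-flat.

Fix $r_0>0$ below the injectivity radius of $M$. By Fubini's theorem, there are
points $y_i\in Y$ with $\int_{B(y_i,r_0)}g_0\to0$. Rescale $(\xi,\Phi)$ to have
norm $1$ at $y_i$; this does not change $g_0$. Since $A$ is compact, we may
assume that the points $y_i$ and these initial values converge. Along the
geodesics from $y_i$, the system \eqref{jacobi} is a linear ordinary
differential equation. So the rescaled solutions converge smoothly, in normal
coordinates, to a non-zero solution on a ball in a limiting leaf. This solution
has $\Phi=0$. It is therefore a non-zero parallel field with values in $N_1$,
contrary to the definition of $N_0$.
\end{pf}

By Lemma \ref{liouville} and \eqref{Nzero}, the component $\Phi$ of a flat
section of $\nu$ is parallel along the leaves. Put
\[ P=\{\xi\in N\mid(\xi,0)\in\nu\},\qquad Q=P\cap IP\cap JP\cap KP . \]
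These are analytic subbundles of $N_0$, parallel along the leaves. On $P$, the
Bott connection coincides with $\nabla$. The horizontal vectors tangent to $A$
are exactly the lifts of $E\oplus P$.

\begin{lemma}\label{shear}
For $(\xi,\Phi)\in\nu$, we have $\Phi(E)\subset Q$. In particular, $P=0$ implies
$\nu=0$.
\end{lemma}

\begin{pf}
The map $\nu/P\to\Hom_\HH(E,N)$ is an injective map of bundles on the compact
manifold $A$. So $\operatorname{dist}(\xi,P)\leq C|\Phi|$ on $\nu$. Transport
$(\xi,\Phi)$ by the Bott connection along the leafwise geodesic with velocity
$e$. In a parallel frame, $\Phi$ and $P$ are constant, and
$\xi(t)=\xi+t\Phi e$. Letting $t\to\infty$, we obtain $\Phi e\in P$. Since
$\Phi(E)$ is $\HH$-invariant, it lies in $Q$.
\end{pf}

It remains to show that $P=0$. We prove first that $P=Q$, and then that $Q=0$.

\subsection{The bundle $P$ is quaternionic}

\begin{lemma}\label{PQ}
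We have $P=Q$.
\end{lemma}

\begin{pf}
Suppose that $P\neq Q$. Let $\Omega\to A$ be the unit sphere bundle of
$P\cap Q^\perp$. Parallel transport lifts the foliation of $A$ to $\Omega$, and
the lifted leaves are hyperk\"ahler manifolds.

{\bf Step 1:} {\it A family of maps $F_t:\Omega\to M$.} The conormal bundle
$\nu^*\subset T^*A$ is coisotropic. Its characteristic leaves are the flat
sections of $\nu^*$. For $v\in\Omega$, define $\lambda_v\in\nu^*$ by
$\lambda_v(\xi,\Phi)=\langle v,\xi\rangle$. If $v$ is parallel and $(\xi,\Phi)$
is flat, then the derivative of $\langle v,\xi\rangle$ along $e$ is
$\langle v,\Phi e\rangle$, which vanishes by Lemma \ref{shear}. So
$v\mapsto\lambda_v$ takes the leaves of $\Omega$ to characteristic leaves.

Consider $P$ as a horizontal subbundle of $TA$, and put
$h(\lambda)=\frac12\big|\lambda|_P\big|^2$ for $\lambda\in T^*A$. The Bott
connection preserves $P$ and its metric. Hence $h$ is constant on the
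characteristic leaves, and its Hamiltonian flow $\phi_t$ preserves $\nu^*$ and
the characteristic foliation. For small $t$, let $F_t(v)\in M$ be the projection
of $\phi_t(\lambda_v)$.

The velocity $\partial_tF_t$ is the vector of $P$ dual to
$\phi_t(\lambda_v)|_P$. It equals $v$ for $t=0$, and it is parallel along the
leaves of $\Omega$. So for a vector $e$ tangent to a leaf,
\[ \nabla_t\,dF_t(e)=\nabla_e\,\partial_tF_t=0 . \]
It follows that the restriction of $F_t$ to each leaf has $\HH$-linear
differential. In particular, this restriction is holomorphic, and its tension
vanishes.

{\bf Step 2:} {\it A harmonic measure.} By a theorem of Garnett \cite{Ga}, the
compact foliated manifold $\Omega$ carries a probability measure which
annihilates the leafwise Laplacians of all smooth functions, and its support is
a union of leaves. To a unit vector $e$ tangent to a leaf we attach the probe
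$u(q)=\exp(qe)$, with the exponential taken in the leaf. Average these probes
over the unit spheres, and then over Garnett's measure. We obtain a harmonic
measure $\mu$ such that $C_\mu$ is a union of leaves, and $\supp\mu$ contains
all our probes based in $C_\mu$. By Step 1, the family $F_t$ is admissible.

{\bf Step 3:} {\it The contradiction.} Fix $p\in C_\mu$ and a small
neighbourhood $Y$ of $p$ in its leaf. Extend $F_t$ to a family $F_s$, $s\in S$,
as in Proposition \ref{hull}. Consider the map
\[ \Psi:S\times Y\to M,\qquad\Psi(s,y)=F_s(y). \]
By Proposition \ref{complexify}, $\nabla_e\partial_sF_s=\nabla_sdF_s(e)=0$ for
$e\in TY$. This has two consequences.

First, the span of the fields $\partial_sF_s$ is parallel along $Y$. For generic
$s$ it is $\HH$-invariant at $p$, and hence on all of $Y$. So the image of
$d\Psi$ is $\HH$-invariant on a dense open set.

Second, $dF_s(TY)$ has real rank $4m$ and is parallel along $S$. It is also
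parallel along $Y$, since $F_s(Y)$ is quaternionic and therefore totally
geodesic.

The generic rank of $\Psi$ exceeds $4m$, because $\partial_tF_0=v\notin E$. This
contradicts Lemma \ref{maximal}.
\end{pf}

\subsection{Vanishing of the normal bundle}

\begin{lemma}\label{integrable}
We have $R(P,P)E=0$.
\end{lemma}

\begin{pf}
For $a,b\in P$, put $\Phi_{ab}=R(a,b)|_E$. By \eqref{Nzero}, it takes values in
$N$. Extend $a,b$ to local sections of $P$ which are parallel along the leaves.
Their horizontal lifts are vector fields on $A$ which preserve the foliation. So
their bracket defines a flat section of $\nu$, and its vertical component is
$\pm\Phi_{ab}$. Hence $\Phi_{ab}(E)\subset P$ by Lemma \ref{shear}, and
$\Phi_{ab}$ is parallel along the leaves:
\begin{equation}\label{parallelR}
(\nabla_eR)(a,b)e'=0\qquad\text{for }e,e'\in E .
\end{equation}

Differentiate the identity $\langle R(e,e')a,b\rangle=0$ along a vector
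$(\xi,\Phi)\in TA$. The terms with derivatives of $a$ and $b$ vanish by
\eqref{Nzero}. The term $\langle(\nabla_\xi R)(e,e')a,b\rangle$ vanishes by the
second Bianchi identity and \eqref{parallelR}. What remains is
\[ \langle\Phi_{ab}e,\Phi e'\rangle=\langle\Phi e,\Phi_{ab}e'\rangle . \]
Take $e'=qe$ with $q$ imaginary. Both maps are $\HH$-linear and $q$ is
skew-symmetric, so $\langle\Phi_{ab}e,q\Phi e\rangle=0$. We may take
$\Phi=\Phi_{a'b'}$ here. Thus, for fixed $e$, the real span $V\subset P$ of the
vectors $R(a,b)e$ satisfies
\begin{equation}\label{totreal}
qV\perp V\qquad\text{for }q=I,J,K .
\end{equation}

For $c\in P$, let $\beta(c):P\to P$ be the composition of $R(e,c)$ with the
orthogonal projection to $P$. It is skew-symmetric, and it is $\HH$-linear by
Lemma \ref{PQ}. The symmetries of $R$ give
\begin{equation}\label{beta}
\langle\beta(c)a,b\rangle=\langle R(a,b)e,c\rangle,\qquad
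\beta(a)c-\beta(c)a=R(c,a)e\in V .
\end{equation}
Let $w\in V$ and $q\in\{I,J,K\}$. By \eqref{totreal} and the first formula,
$\beta(qw)=0$. By the second formula, $q\beta(a)w=\beta(a)(qw)\in V$. So
$I\beta(a)w$ and $J\beta(a)w=K\,I\beta(a)w$ both lie in $V$, and \eqref{totreal}
forces $\beta(a)w=0$. Therefore
\[ \langle R(c,a)e,w\rangle
   =-\langle c,\beta(a)w\rangle+\langle a,\beta(c)w\rangle=0 . \]
Thus $V\perp V$, that is, $V=0$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{nuzero}]
By \eqref{Nzero} and Lemma \ref{integrable}, $R(a,b)E\subset E$ for all
$a,b\in E\oplus P$. So the bracket of two horizontal vector fields on $A$ is
horizontal. In other words, the horizontal lift of $E\oplus P$ is integrable.
Along an integral manifold, the bundle $E$ is parallel, and the image of $d\pi$
is the $\HH$-invariant space $E\oplus P$. By Lemma \ref{maximal}, $P=0$. By
Lemma \ref{shear}, $\nu=0$. This also proves Theorem \ref{closed}.
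\end{pf}

\section{Strict concavity of the energy}\label{concavity}

In this section, $M$ has no irreducible trianalytic subvarieties other than the
points and $M$.

\subsection{Removing the degenerate directions}

\begin{theorem}\label{perturb}
For every compact set $C\subset U\setminus\Delta$, there is a smooth function
$\varphi$ on $U$ such that $\cH\varphi(\bar e)>0$ for all degenerate vectors
$\bar e$ based in $C$.
\end{theorem}

\begin{pf}
We use a duality argument in the manner of Sullivan \cite{Su}. Let $D$ be the
compact set of unit degenerate vectors based in $C$. Suppose that no $\varphi$
exists. Then the linear space of functions $\cH\varphi|_D$ misses the open cone
of positive continuous functions on $D$. By the Hahn--Banach theorem, it is
annihilated by a probability measure on $D$. Attach to $\bar e\in D$ the probe
$u(q)=\exp(q\bar e)$ in $U$. Since
$\Delta_\HH(\varphi\circ u)(0)=\cH\varphi(\bar e)$, we obtain a harmonic measure
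$\mu$ on $U$.

Consider the geodesic interpolation
\[ F_t(x,y)=\exp_x(t\exp_x^{-1}y),\qquad0<t<1 . \]
We claim that this family is admissible. Put $w_t=F_t\circ u$ and
$v=\partial_tw_t$. The field $dw_t(q)$ is the Jacobi field with boundary values
$q\bar e$. By Lemma \ref{distance}, it equals $qe(t)$. So $dw_t$ is $\HH$-linear
and parallel in $t$.

The tension $\tau(t)$ of $w_t$ vanishes for $t=0$ and $t=1$. Differentiating the
Jacobi equation along $\HH$, we obtain
\[ \nabla_t^2\tau=R(v,\tau)v
   +\sum_q\big((\nabla_vR)(v,qe)qe+(\nabla_{qe}R)(v,qe)v\big). \]
The first terms in the sum add up to zero by Lemma \ref{linalg} (ii). So do the
second terms, because the second Bianchi identity gives, for any $z$,
\[ \langle(\nabla_{qe}R)(v,qe)v,z\rangle
   =-\langle(\nabla_vR)(z,qe)v,qe\rangle
    -\langle(\nabla_zR)(qe,v)v,qe\rangle . \]
Hence $\tau$ is a Jacobi field vanishing at both ends, and $\tau=0$. This proves
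the claim.

Fix $u\in\supp\mu$, put $p=u(0)$, and extend $F$ as in Proposition \ref{hull}.
The map $s\mapsto F_s(p)$ is not constant, because $p\notin\Delta$. Near a
generic $s$, its image is therefore a quaternionic submanifold of positive
dimension. By Proposition \ref{complexify}, there is a non-zero parallel vector
field along this map. So the map is not a submersion, and the submanifold is
non-trivial. By Theorem \ref{closed}, this contradicts our assumption on $M$.
\end{pf}

\subsection{Broken geodesics}

Fix $N\geq2$.\footnote{The normal bundle $N$ of Section \ref{closure} is no
longer needed.} Call $(x_0,\dots,x_N)\in M^{N+1}$ a {\bf chain} if
$(x_{i-1},x_i)\in U$ for all $i$. A chain is the same as a broken geodesic
$[0,1]\to M$ with short segments and breaks at the times $i/N$. Its energy is
\[ \cE=N\sum_{i=1}^N\rho(x_{i-1},x_i). \]
We consider $M^{N+1}$ as a complex manifold, with the complex structure $I$.

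\begin{definition}
A real function $h$ on a complex manifold has {\bf concavity $r$} at a point if
$dh\neq0$ there, and its Levi form is negative definite on an $r$-dimensional
complex subspace of $\ker\partial h$.
\end{definition}

This is an open condition on the 2-jet of $h$.

\begin{proposition}\label{concave}
Let $\mathcal C$ be a compact set of chains with $x_0\neq x_1$. There are smooth
functions $\cE'$, arbitrarily close to $\cE$ in the $C^\infty$-topology on
compact sets, which have concavity $n$ at every point of $\mathcal C$.
\end{proposition}

\begin{pf}
Apply Theorem \ref{perturb} to the set of pairs $(x_0,x_1)$ occurring in
$\mathcal C$. Consider $\varphi(x_0,x_1)$ as a function on chains, and put
$\cE_\epsilon=\cE-\epsilon\varphi$.

At a given chain, the parallel fields along the broken geodesic form a subspace
$\Pi\cong\HH^n$ of $TM^{N+1}$. By Lemma \ref{distance}, $d\cE=0$ and
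$\cH\cE\leq0$ on $\Pi$. If $e\in\Pi$ is non-zero and $\cH\cE(e)=0$, then $e$ is
degenerate on each segment. For such $e$,
\begin{equation}\label{deg}
\nabla^2\cE(qe,\cdot)=0\ \text{ for all }q\in\HH,\qquad\cH\varphi(e)>0 .
\end{equation}

Since $x_0\neq x_1$, the gradient $\zeta$ of $\cE$ does not vanish on
$\mathcal C$. For small $\epsilon$, let $e\mapsto\tilde e$ be the projection of
$\Pi$ to $\ker\partial\cE_\epsilon$ along $\C\zeta$. It is complex linear, and
$|\tilde e-e|=O(\epsilon|e|)$. Put $L_\epsilon(e)=\cL\cE_\epsilon(\tilde e)$.
For $|e|=1$ we have, uniformly on $\mathcal C$,
\[ L_\epsilon(e)+L_\epsilon(Je)\leq\cH\cE(e)
   -\epsilon\Big(\cH\varphi(e)-C\sum_q|\nabla^2\cE(qe,\cdot)|\Big)
   +C\epsilon^2 . \]
By \eqref{deg}, the expression in large brackets has a positive lower bound on a
neighbourhood of the compact set $\{\cH\cE(e)=0\}$. Outside this neighbourhood,
$\cH\cE(e)$ has a negative upper bound. So the left side is negative everywhere
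when $\epsilon>0$ is small. It remains to apply Lemma \ref{linalg} (iii).
\end{pf}

\section{Morse theory and connectedness}\label{morse}

\subsection{The space of paths}

For a map $f=(f_1,f_2):Y\to X\times X$, put
\[ \Path(f)=\{(y,\gamma)\mid y\in Y,\ \gamma:[0,1]\to X,\
   \gamma(0)=f_1(y),\ \gamma(1)=f_2(y)\}. \]
The constant paths form a copy of $f^{-1}(\Delta)$ in $\Path(f)$.

\begin{theorem}\label{main}
Let $X$ satisfy $(*)$, with $\dim_\C X=2n$. Let $Y$ be a compact irreducible
complex variety, $f:Y\to X\times X$ a finite holomorphic map, and
$c=4n-\dim_\C Y$.
\begin{description}
\item[(i)] If $Y$ is smooth, the pair $(\Path(f),f^{-1}(\Delta))$ is
$(n-c)$-connected.
\item[(ii)] If $Y$ is normal and projective, and $c<n$, this pair is
$1$-connected.
\end{description}
\end{theorem}

\begin{pf}
We use the metric given by $(*)$. In both cases $Y$ is embedded in a compact
complex manifold $B$, namely $Y$ itself or a projective space. Choose a complex
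Whitney stratification of $Y$ whose open stratum is the smooth locus. The other
strata have codimension at least 2.

{\bf Step 1:} {\it Reduction to finite dimensions.} Fix $b>0$, and take $N$ so
large that $\sqrt{2b/N}$ is less than the injectivity radius. Put
\[ W=\{(y,x_0,\dots,x_N)\mid y\in Y,\ f(y)=(x_0,x_N),\ \cE<b\}
   \subset B\times X^{N+1}. \]
This is an open subset of $Y\times X^{N-1}$, with the product stratification.
Its codimension in $B\times X^{N+1}$ is $\dim B+c$. The part of $\Path(f)$
formed by piecewise smooth paths of energy less than $b$ deformation retracts
onto $W$ (\cite{Mi}, \S\S16--17).

The function $\cE:W\to[0,b)$ is proper and real analytic. So its stratified
critical values are discrete, and for small $a>0$ the inclusion of
$\cE^{-1}(0)=f^{-1}(\Delta)$ in $\{\cE\leq a\}$ is a homotopy equivalence. Since
$b$ is arbitrary, it suffices to prove the required connectivity for the pairs
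\begin{equation}\label{pair}
\big(\{\cE\leq a'\},\{\cE\leq a\}\big),
\end{equation}
where $0<a<a'<b$ are regular values. By Thom's isotopy lemma, this pair does not
change under a small perturbation of $\cE$.

The critical points of $\cE$ on any stratum are geodesics of constant speed.
Those with $a\leq\cE\leq a'$ therefore have a compact neighbourhood
$W_0\subset W$ on which $x_0\neq x_1$. For a small perturbation, the critical
points between the levels $a$ and $a'$ remain in $W_0$.

{\bf Step 2:} {\it The perturbation.} Let $\cE'$ be the function of Proposition
\ref{concave} for the image of $W_0$ in $X^{N+1}$.

Each fiber of $f$ is finite. So every point of $X\times X$ has a neighbourhood
$O$ for which some smooth function on $B$ is strictly plurisubharmonic near
$f^{-1}(O)$. Glue these functions by a partition of unity on $X\times X$. We
obtain a function $\psi(y,x_0,x_N)$ whose Levi form is positive definite on $TB$
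at all points of $W$.

We claim that $\cE'-\delta\psi$ has concavity $n+\dim B$ on $W_0$, for small
$\delta>0$. Let $V\subset\ker\partial\cE'$ be an $n$-dimensional subspace of
$TX^{N+1}$ on which $\cL\cE'$ is negative definite. Project $TB\oplus V$ to
$\ker\partial(\cE'-\delta\psi)$, along the complex line spanned by the gradient
of $\cE'$. This changes a vector $(w,v)$ by $O(\delta(|v|+|w|))$. So the Levi
form of $\cE'-\delta\psi$ on the projected vector is at most
\[ -\kappa|v|^2-\kappa\delta|w|^2+C\delta|v|(|v|+|w|)
   +C\delta^2(|v|+|w|)^2, \]
with constants $\kappa,C>0$ uniform on $W_0$. This is negative for small
$\delta$, which proves the claim.

Stratified Morse functions are dense (\cite{GM}, Part I, \S2.2). So we may
replace $\cE$ in \eqref{pair} by a function $h$ which is Morse on $W$ and has
concavity $n+\dim B$ on $W_0$.

{\bf Step 3:} {\it Critical points in the smooth locus.} At such a point, $TW$
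is contained in the hyperplane $\ker\partial h$, where it has codimension
$\dim B+c-1$. So the Levi form of $h|_W$ is negative definite on a complex
subspace $V'\subset TW$ of dimension
\[ r\geq(n+\dim B)-(\dim B+c-1)=n-c+1 . \]
A real subspace of $V'$ of dimension greater than $r$ contains a complex line.
The Hessian of $h|_W$ cannot be non-negative on this line, since its trace there
is negative. Hence the Morse index is at least $n-c+1$. This proves (i). In case
(ii), it shows that these critical points add cells of dimension at least 2.

{\bf Step 4:} {\it Critical points on the singular strata.} We use two theorems
of Goresky and MacPherson (\cite{GM}, Part I, \S3.7 and Part II, \S3.2). The
Morse data at a critical point is the product of the tangential and the normal
Morse data. For a complex space, the normal Morse data has the homotopy type of
$(\operatorname{Cone}L,L)$, where $L$ is the complex link of the stratum. So the
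Morse data is $1$-connected as soon as $L$ is connected.

We may compute $L$ at a general point of the stratum. There, a general
transversal slice is a normal germ of dimension at least 2, and $L$ is the Milnor
fiber of a general linear function $\ell$ on it. The total space of the Milnor
fibration is connected, because the germ is irreducible. The divisor $\ell=0$ is
generically reduced, so a small loop around it gives a section of this fibration
over a circle. Therefore $L$ is connected. This proves (ii).
\end{pf}

\subsection{Proofs of the main results}

\begin{pf}[Proof of Theorem \ref{FH}]
Assume first that $Y$ is normal and $f$ is finite. The projection
$\Path(f)\to Y$ is a fibration. Its fiber has the homotopy type of the loop
space of $X$, which is connected because $\pi_1(X)=1$. So $\Path(f)$ is
connected, and $\pi_1(\Path(f))\to\pi_1(Y)$ is surjective. Both claims now
follow from Theorem \ref{main} (ii).

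In general, let $\tilde Y$ be the normalization of $Y$, and
$\tilde Y\to Y'\to X\times X$ the Stein factorization. The variety $Y'$ is
normal and projective, so the preimage of $\Delta$ in $Y'$ is connected. The map
$\tilde Y\to Y'$ is proper with connected fibers. Hence the preimage of $\Delta$
in $\tilde Y$ is connected, and so is its image $f^{-1}(\Delta)$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{FHcor}]
We follow \cite{FH} and \cite{FL}. For (i), take $Y=Z_1\times Z_2$. For (ii),
take $Y=Z\times Z$. Then $Z\times_XZ$ is connected. The diagonal is open and
closed in it, since the morphism is unramified. So the morphism is injective,
proper and unramified, and hence a closed embedding. For (iii), take
$Y=Z\times Z$ again. The diagonal map $\pi_1(Z)\to\pi_1(Z)\times\pi_1(Z)$ is
surjective, so $\pi_1(Z)=1$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{BL}]
Apply Theorem \ref{main} (i) to the embedding $f:Z\times Z\to X\times X$, for
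which $c=2k$. The map $\Path(f)\to Z$, $\gamma\mapsto\gamma(0)$, is a fibration,
and the constant paths form a section. Its fiber $T$ satisfies
$\pi_i(T)=\pi_{i+1}(X,Z)$, and is connected because $\pi_1(X)=1$. The section is
surjective on $\pi_i$ for $i\leq n-2k$. Hence $\pi_i(T)=0$ for $i\leq n-2k$.

The claim on cohomology follows from the relative Hurewicz theorem. The claim on
Picard groups then follows from Hodge theory and the exponential sequence.
\end{pf}

\begin{remark}\label{sharp}
Let $X=S^{[n]}$, $n\geq2$, where $S$ is a projective elliptic K3 surface. The
elliptic fibration induces a map $p:X\to\C P^n$ with connected fibers.

Take two general complete intersections in $\C P^n$, of positive complementary
dimensions and of degree greater than one. By Bertini's theorem, their preimages
are irreducible. The codimensions of these preimages add up to $n$, and their
intersection is disconnected. So the bound in Theorem \ref{FH} is sharp.

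Now let $Z=p^{-1}(D)$, where $D$ is a general hypersurface of large degree. Then
$Z$ is smooth, and $b_{n-1}(Z)\geq b_{n-1}(D)>b_{n-1}(X)$. So $(X,Z)$ is not
$n$-connected, and the bound in Theorem \ref{BL} is attained for $k=1$.
\end{remark}

\end{document}
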